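# Gromov–Witten theory of Nakajima quiver varieties: rationality, flops and semisimplicity

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every Nakajima quiver variety, we prove that the equivariant Gromov–Witten classes in all genera are rational in the Kähler parameters and invariant under variation of stability. We also prove that the equivariant quantum cohomology is semisimple and equals the Baxter algebra. Divisors generate the quantum ring when the framing is large. They also do so for Hilbert schemes of points on $\mathcal A_n$ and on $[\mathbb C^2/\mathbb Z_{n+1}]$, as conjectured by Maulik–Oblomkov and by Zhou. An example of type $E_7$ shows that they do not generate in general, which answers a question of Maulik and Okounkov.

## 1. Introduction

### 1.1. Results

Let $Q$ be a finite quiver, with loops and multiple edges allowed. Let $X=X_\theta=\mathcal M_\theta(v,w)$ be a nonempty Nakajima variety. We assume all $v_i>0$, and we take $\theta$ generic: $\theta\cdot u\ne0$ for all dimension vectors $0\neq u\le v$. Let $T$ be the torus scaling the arrows, the framing lines and the symplectic form, and let $\mathfrak t$ be its Lie algebra.

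Write $V_i$ for the tautological bundles, $D_i=c_1(V_i)$, and $q^\beta=\prod q_i^{\beta\cdot D_i}$. For $2g-2+n>0$ put
$$\Omega^\theta_{g,n}(\gamma_1,\dots,\gamma_n)=\sum_\beta q^\beta\,\mathrm{st}_*\Big(\prod \mathrm{ev}_i^*\gamma_i\cap[\overline M_{g,n}(X_\theta,\beta)]^{\rm vir}\Big),$$
where $\mathrm{st}$ is the map to $\overline M_{g,n}$. The case $(g,n)=(0,3)$ defines the quantum product $*$. Any two generic stabilities are related by a Lagrangian correspondence $\Phi:H_T^*(X_\theta)\to H_T^*(X_{\theta'})$, recalled in §2.3.

**Theorem A.** For all $Q,v,w,g,n$:

1. $\Omega^\theta_{g,n}(\gamma_1,\dots,\gamma_n)$ is the expansion of an element of $H^*(\overline M_{g,n})\otimes\mathbb Q(q)\otimes\mathbb Q(\mathfrak t)$.
2. As rational functions, $\Omega^{\theta'}_{g,n}(\Phi\gamma_1,\dots,\Phi\gamma_n)=\Omega^\theta_{g,n}(\gamma_1,\dots,\gamma_n)$.

Part (2) is the crepant transformation conjecture, in all genera, for variation of stability of quiver varieties.

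**Theorem B.** The quantum cohomology of every Nakajima variety is semisimple over $\mathbb Q(q)(\mathfrak t)$.

Neither theorem assumes that the fixed points are isolated. When they are not, the classical ring has nilpotents even after localization.

**Theorem C.**

1. If $w_i\ge v_i$ for all $i$, quantum multiplication by $\sum D_i$ has simple spectrum.
2. Let $\mathcal A_n$ be the minimal resolution of $\mathbb C^2/\mathbb Z_{n+1}$. On $\mathrm{Hilb}^m(\mathcal A_n)$ and on $\mathrm{Hilb}^m([\mathbb C^2/\mathbb Z_{n+1}])$, the operators of quantum multiplication by divisors have simple joint spectrum, for all $m,n$.
3. There is a 12-dimensional quiver variety of type $E_7$ whose quantum cohomology is not generated by divisors.

**Corollary D** (Conjecture 1 of [MO]). After localization in the Kähler and equivariant parameters, the Baxter subalgebra of the Yangian acts on $H_T^*(X)$ as the algebra of modified quantum multiplication.

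Theorem C(2) is the hypothesis of the conditional results in [Mau, §4.5], [MOb1, §6.3], [MOb2, §8.3], [Ch, §6] and [Zh, §7.5], so these now hold unconditionally. In particular, the relative Donaldson–Thomas ring of $[\mathbb C^2/\mathbb Z_{n+1}]\times\mathbb P^1$ is the quantum ring of $\mathrm{Hilb}^m([\mathbb C^2/\mathbb Z_{n+1}])$. By Theorem A, it is isomorphic to the relative Donaldson–Thomas ring of $\mathcal A_n\times\mathbb P^1$, equivariantly for the full two-dimensional torus.

### 1.2. Earlier work

For $\mathrm{Hilb}^m(\mathbb C^2)$, Okounkov and Pandharipande [OP] proved rationality in genus zero, semisimplicity and generation by the divisor. Pandharipande and Tseng [PT] treated all genera. The higher genus theory of other Nakajima varieties is raised as an open question in [IPT].

Maulik and Oblomkov [MOb1] computed the divisor operators for $\mathrm{Hilb}^m(\mathcal A_n)$ and conjectured Theorem C(2) in that case. Zhou [Zh] stated the orbifold version, and proved the DT correspondences when one insertion is a divisor.

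Maulik and Okounkov [MO] computed the divisor operators for every quiver. Their formula is rational and covariant under flops. They conjectured that the whole product is rational (§1.1.2), asked whether divisors always generate (Question 1), and proved that they do for the Jordan quiver.

In quasimap K-theory, analogues of three-point rationality and of Corollary D are due to Smirnov [Sm] and to Aganagic and Okounkov [AO]. Other results on crepant transformations include [CIJ, GW] in genus zero and [ILLW] for simple flops in all genera.

### 1.3. Method

For large framing, we show that every geometric component of the spectrum of the quantum ring contains the branch of an *isolated* fixed point (§3). On those branches, the qKZ equations determine the Givental–Teleman $R$-matrix (§4). We then send the extra framing to infinity (§5). Enlarging the framing is a device used for quasimaps in [Ok, Sm].

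Theorem B comes from Hodge–Riemann positivity, in the spirit of [dCM, Wi], combined with the flop $\theta\to-\theta$.

## 2. Preliminaries

### 2.1. Conventions and standard facts

Degrees are complex degrees. A point of $X$ consists of maps $B_h$ along the arrows of the doubled quiver, together with maps $I:W\to V$ and $J:V\to W$. The torus scales these with weights $t_h$, $0$ and $\hbar$ respectively, where $t_h+t_{\bar h}=\hbar$. We write $t$ for the collection of these parameters.

The framing is a sum of lines $W_j$, of weight $a_j$, at vertices $i(j)$. Let $A\subset T$ be the framing torus, so that its Lie algebra $\mathfrak a$ is $\{t=0\}$. The stability $\theta_+=(1,\dots,1)$ requires that $W$ generate $V$.

We use the following facts.

- The map $\pi:X\to X_0$ to the affine quotient is projective and semismall, meaning $\dim X\times_{X_0}X\le\dim X$ [Ka; BL, §2.1].
- $H_T^*(X)$ is free over $\mathbb Q[\mathfrak t]$ and generated by the Chern classes of the $V_i$ [MN].
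- In genus zero and for $\beta\ne0$, the virtual class is $\hbar$ times a reduced class [MO, Ch. 7].

Let $\Lambda^+$ be the completed monoid ring, over $\mathbb Q$, of the lattice points in the cone dual to the chamber of $\theta$. For $\theta_+$ it is $\mathbb Q[[q_i]]$. Its fraction field $\Lambda=\Lambda_\theta$ contains $\mathbf k=\mathbb Q(q)$.

Evaluation maps are proper, and virtual dimensions do not depend on $\beta$. Hence $\Omega_{g,n}$ has coefficients in $\Lambda^+\otimes\mathbb Q(\mathfrak t)$, and $*$ is defined over $\Lambda^+[\mathfrak t]$.

### 2.2. Stable envelopes and shift operators

Let $\mathbb C^*\subset A$ scale a summand of $W$, with equivariant parameter $a$. Each fixed component $F$ is a product of two quiver varieties. Its normal bundle is $N^+\oplus N^-$, where $N^\pm$ has weight $\pm a$ and rank $c_F=\frac12\operatorname{codim}F$. The two stable envelopes
$$\mathrm{Stab}^\pm:H_T^*(X^{\mathbb C^*})\to H_T^*(X)$$
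have the following properties [MO, §§3.3, 4.4].

**(S1)** They are triangular with respect to fixed components. For $\gamma\in H_T^*(F)$, we normalize them by $\mathrm{Stab}^\pm(\gamma)|_F=\mathsf e(N^\pm)\gamma$. The restriction to $F'\ne F$ has degree less than $c_{F'}$ in $a$.

**(S2)** The inverse of $\mathrm{Stab}^\pm$ is the adjoint of $\mathrm{Stab}^\mp$.

Now let the summand be $W_j$. Let $v^{(j)}$ be the dimension vector attached to it on a fixed component, and put $\tau_j=e^{z\,\partial/\partial a_j}$. Define the qKZ operator
$$\mathbb S_j=\mathrm{Stab}^-\circ q^{v^{(j)}}\tau_j\circ(\mathrm{Stab}^+)^{-1},\qquad S_j=\mathbb S_j|_{z=0}.\tag{2.1}$$

Write $\partial_i=q_i\,\partial/\partial q_i$. The fundamental solution $M=1+O(q)$ has $q$-coefficients rational in $\mathfrak t$ and $z$, and satisfies
$$M\circ(z\partial_i+D_i*)=(z\partial_i+D_i\cup)\circ M.$$

Maulik and Okounkov identify (2.1) with the geometric shift operator [MO, Theorem 1.4.1 and Chs. 8–9]. In the conventions of [Ir, §3], this gives:

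**(S3)** $S_j$ is quantum multiplication by a class, also denoted $S_j$. The operator $M\mathbb S_jM^{-1}$ acts on restrictions to each $F$ by
$$q^{v^{(j)}}\,\mathsf e(N^-)\circ\tau_j\circ\mathsf e(N^+)^{-1}.$$

The signs in the formula of [MO] come from polarizations, and are absent in the normalization (S1).

### 2.3. Flop correspondences

Let $\mu$ be the moment map, and choose a generic central value $\zeta$. The $\theta$-stable quotient of $\mu^{-1}(\mathbb C\zeta)$ is a smooth family over $\mathbb A^1$ with central fibre $X_\theta$. The other fibres are affine and independent of $\theta$.

Let $\Phi_{\theta'\theta}$ be the specialization of their diagonal. It is a $T$-invariant cycle in $X_{\theta'}\times_{X_0}X_\theta$. In the same way, $\mathrm{Stab}^\pm$ are the specializations of the attracting and repelling correspondences [MO, §3.7].

**Lemma 2.1.** The maps $\Phi$ are graded isometries, with $\Phi(1)=1$ and $\Phi_{\theta''\theta'}\Phi_{\theta'\theta}=\Phi_{\theta''\theta}$. In ordinary cohomology they preserve every polynomial in tautological Chern classes. Moreover,
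$$\Phi\circ\mathrm{Stab}^\pm=\mathrm{Stab}^\pm\circ(\Phi\otimes\Phi).$$
In particular, $\Phi$ intertwines the operators $\mathbb S_j$.

*Proof.* On the general fibre these identities are tautologies. Specialization commutes with convolution [CG, §2.7] and with tautological Chern classes. This proves the nonequivariant assertions, and $\Phi(1)=1$ follows by degree.

Each identity of correspondences takes place in the Borel–Moore homology of a support whose dimension is at most that of the classes involved. It is therefore an identity of cycles, and holds equivariantly. For compositions of the $\Phi$, the dimension bound is semismallness.

For stable envelopes, the support consists of the pairs $(x,y)\in X_{\theta'}\times F$ such that $\pi(x)$ flows to $\pi(y)$. The part where $x$ flows to the component $F'$ has dimension at most
$$c_{F'}+\dim F'\times_{X_0}F\le c_{F'}+\tfrac12(\dim F'+\dim F)=\tfrac12(\dim X+\dim F),$$
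as required.

Finally, the transpose of $\Phi_{\theta'\theta}$ is its inverse $\Phi_{\theta\theta'}$, so it is an isometry. ∎

## 3. Large framing: the quantum ring

In §§3–4 we assume $w\ge v$.

The components of $X^A$ are products $\prod_j\mathcal M_\theta(v^{(j)},\epsilon_{i(j)})$, where the $\epsilon_i$ are the coordinate vectors. The *support* of such a component, or of a point in it, is $\{j:v^{(j)}\ne0\}$.

Call a component *standard* if its support has $|v|=\sum v_i$ elements. Equivalently, each $v^{(j)}$ is $0$ or $\epsilon_{i(j)}$. A standard component is an affine space whose coordinates are the loops at the occupied vertices. It contains a single $T$-fixed point $p$, which we also call standard. The list of standard components, and the $T$-weights on each of them, do not depend on $\theta$.

Put $D=\sum D_i$ and $P(\xi)=\det(\xi-D*)$. At $t=0$ the product is classical, so
$$P|_{t=0}=\prod_{F\subset X^A}\Big(\xi-\sum_j|v^{(j)}|\,a_j\Big)^{\dim H^*(F)}.\tag{3.1}$$
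A standard component gives a simple root of (3.1), which we call a standard root.

Let
$$\mathcal O=(\Lambda^+\otimes\mathbb Q(\mathfrak a))[[t]].$$
By Hensel's lemma, each standard $p$ determines an idempotent $e_p\in H_T^*(X)\otimes_{\mathbb Q[\mathfrak t]}\mathcal O$ and a character $\chi_p$, with $x*e_p=\chi_p(x)e_p$. The operator $D*-\chi_p(D)$ is invertible over $\mathcal O$ on the complementary summand.

**Proposition 3.1.** Let $\theta=\theta_+$. Every irreducible factor of $P$ in $\overline\Lambda[\mathfrak t][\xi]$ has a standard root at $t=0$.

*Proof.* **Step 1: the fixed components belonging to a factor.** Let $P_1$ be a monic irreducible factor. It is defined over a finite extension of $\Lambda$. Extend to that field the valuation given by the order of vanishing at $q=0$. Let $\mathcal V$ be the resulting discrete valuation ring, with uniformizer $s$ and residue field $\kappa$.

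Choose a character of the quantum ring that sends $D$ to a root of $P_1$. Let $\mathcal B$ be the image of $H_T^*(X)\otimes\mathcal V$ under it. This is a domain, finite over $\mathcal V[\mathfrak t]$, and $\mathcal B/s\mathcal B$ is a quotient of the classical ring $H_T^*(X)\otimes\kappa$.

By going-down, the minimal primes over $s\mathcal B$ contract to $(s)$. By the localization theorem, each is therefore the kernel $\mathfrak q_Z$ of a map $\mathcal B\to\kappa[\mathfrak t]$ given by restriction to a point of some component $Z$ of $X^T$.

Among the $Z$ that occur, choose one whose support has the largest size. We claim that it is standard. Suppose it is not.

**Step 2: a hyperplane.** Since $W$ generates $V$, each weight of $V$ at a fixed point has the form
$$a_m-\sum_{h\in\text{path}}t_h,\qquad m\in\text{support}.\tag{3.2}$$
Also, $m$ lies in the support if and only if $a_m$ itself is a weight.

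As $Z$ is not standard, some arrow $h$ acts nontrivially on the image of some $W_l$. Thus some $V_i|_Z$ contains the weight $a_l-t_h$. At most $v_i-1$ framing indices at the vertex $i$ then lie in the support. Since $w_i\ge v_i$, we can choose an index $j$ at $i$ outside the support. Put
$$\ell=a_l-a_j-t_h.$$

The hyperplane $\ell=0$ contains the cocharacter with all arrow weights equal to $1$, with $\hbar=2$ and $a_l=1$, and with all other $a_m=0$. The ring $\mathbb C[X_0]$ is generated by traces of cycles and by entries of the products $JB\cdots BI$. This cocharacter scales all of them with positive weight, so its fixed locus in $X$ is compact.

The Poincaré pairings of $X$ and of the fixed components in (2.1) are therefore regular and perfect at the generic point of the hyperplane. By (S2), both $S_j$ and $q^vS_j^{-1}$ are regular there. By (2.1), both are polynomials in $q$.

**Step 3: enlarging the support.** By (S3), the class $S_j|_{q=0}$ vanishes at the fixed points whose support contains $j$. At any other fixed point it equals
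$$\prod_{x\text{ a weight of }V_i}\frac{x-a_j}{a_j-x+\hbar}\ne0.$$
At $Z$ the numerator contains the factor $\ell$. By (3.2), no factor of the denominator is proportional to $\ell$.

Let $\mathfrak p=\mathfrak q_Z+(\ell)$, a prime of $\mathcal B$. We have shown that $S_j$ lies in the maximal ideal of $\mathcal B_{\mathfrak p}$ and divides $q^v$ there. By Krull's principal ideal theorem, $S_j$ lies in a prime of height one contained in $\mathfrak p$. That prime contains $q^v$, hence $s$, so it is $\mathfrak q_{Z'}$ for some $Z'$. Since $S_j|_{q=0}$ vanishes at the points of $Z'$, the support of $Z'$ contains $j$.

Apply the inclusion $\mathfrak q_{Z'}\subset\mathfrak p$ to tautological Chern classes. It shows that the weights of $V$ at $Z$ and at $Z'$ agree modulo $\ell$. So if $m$ is in the support of $Z$, then
$$a_m\equiv a_{m'}-\sum_{h'\in\text{path}}t_{h'}\pmod\ell$$
for some $m'$ in the support of $Z'$. Suppose $m'\neq m$. Since $m\ne j$, this forces $m=l$, $m'=j$ and $\sum t_{h'}=-t_h$. Setting all arrow weights equal to $1$ shows that this is impossible.

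Hence the support of $Z'$ strictly contains that of $Z$. This contradiction proves the claim.

**Step 4.** The reduction of $P_1$ modulo $s$ has the root $D|_Z$. The polynomial $P_1|_{t=0}$ is a product of factors of (3.1), which have integer coefficients. It therefore has the standard root belonging to $Z$. ∎

Standard roots are simple. Consequently, for $\theta_+$:

- $P$ is squarefree, so $D$ generates the quantum ring and the ring is semisimple;
- every primitive idempotent is conjugate over $\overline\Lambda(\mathfrak t)$ to a standard one.

**Proposition 3.2.** For every generic $\theta$, the $S_j$ generate the localized quantum ring, and the structure constants lie in $\mathbf k[\mathfrak t]$. The map $\Phi$ is a ring isomorphism that matches the standard idempotents.

*Proof.* By (S1), $S_j$ is regular at the generic point of $\mathfrak a$. There $M=1$ and $N^-=(N^+)^*$. So, by (S3), $S_j$ acts on the cohomology of each component of $X^A$ as $\pm q^{v^{(j)}}$. Thus the $S_j$ separate each $\chi_p$ from all other characters.

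For $\theta_+$, conjugation shows that the $S_j$ separate all characters. They therefore generate the ring, and $1$ is a cyclic vector for them. By Lemma 2.1, $1$ is cyclic for every $\theta$.

It follows that $x*$ is the unique operator in the algebra generated by the $S_j$ that sends $1$ to $x$. This description is defined over $\mathbf k(\mathfrak t)$ and is preserved by $\Phi$. We have $\mathbf k(\mathfrak t)\cap\Lambda[\mathfrak t]=\mathbf k[\mathfrak t]$, which gives the claim about structure constants. Finally, $e_p$ is characterized by the values $\chi_p(S_j)|_{t=0}$, so it is also preserved by $\Phi$. ∎

Since $\Phi(D)-D$ is an equivariant scalar, Theorem C(1) follows for every $\theta$.

## 4. Large framing: all genera

The classes $\Omega_{g,n}$ now form a semisimple cohomological field theory. By the Givental–Teleman theorem [Gi, Te], this theory is determined by its Frobenius algebra and a unique series $R(z)=1+O(z)$. We use the conventions of [PPZ]. By uniqueness, the coefficients of $R$ are endomorphisms defined over $\Lambda(\mathfrak t)$.

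Fix a standard point $p$, and put
$$\Delta=(e_p,e_p)^{-1},\qquad \rho=\Delta^{1/2}R(-z)e_p.$$
We need two standard properties of $R$.

First, in degrees small relative to $g$, the ring $H^*(M_{g,2})$ is freely generated by $\psi_1,\psi_2$ and the $\kappa$-classes. Modulo $\psi_2$ and the $\kappa$-classes, the graph formula for $\Omega$ reduces to
$$\Omega_{g,2}(x,e_p)\equiv\Delta^g\,\big(x,R(-\psi_1)e_p\big).\tag{4.1}$$

Second, $R$ gives the asymptotic solution of the quantum differential equation:
$$(z\partial_i+D_i*)\rho=\chi_p(D_i)\,\rho.\tag{4.2}$$

Let $\alpha$ range over the weights of $T_pX$. Using Bernoulli numbers, put
$$b(x)=\exp\sum_{k\ge1}\frac{B_{2k}}{2k(2k-1)}x^{2k-1}.$$

**Lemma 4.1.** We have
$$R(-z)e_p=\prod_\alpha b(z/\alpha)\sum_{k\ge0}r_kz^k,$$
where $r_k\in H_T^*(X)\otimes\mathcal O$ is homogeneous of degree $-k$, $r_0=e_p$, and $r_k|_{q=0}=0$ for $k>0$.

*Proof.* Let $\mathcal K=\operatorname{Frac}\mathbb Q(\mathfrak a)[[t]]$. Both $e_p$ and $\Delta^{\pm1}$ are Novikov power series over $\mathcal K$. By (4.1), so are the coefficients of $R(-z)e_p$.

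At $q=0$ we have $\Delta=\prod\alpha$ and
$$\Omega_{g,2}(x,e_p)=x|_p\prod_\alpha\frac{\alpha^g-\lambda_1\alpha^{g-1}+\cdots+(-1)^g\lambda_g}{\alpha}.$$
In the quotient used in (4.1), Mumford's formula says that $\mathrm{ch}_{2k-1}$ of the Hodge bundle is $-B_{2k}\psi_1^{2k-1}/(2k)!$. This gives the stated value at $q=0$.

Put $\nabla_i=\partial_i+\frac12\partial_i\log\Delta=\partial_i-\chi_p(\partial_ie_p)$. This operator is defined over $\mathcal O$. Equation (4.2) becomes
$$\big(D_i*-\chi_p(D_i)\big)r_{k+1}=-\nabla_ir_k.$$
Assume the lemma for $r_k$, and write $r_{k+1}=fe_p+r'$ with $\chi_p(r')=0$. Summing the equation over $i$ shows that $r'$ is defined over $\mathcal O$ and has degree $-k-1$. Applying $\chi_p$ to the next equation gives $\partial_if=-\chi_p(\partial_ir')$. Since $f|_{q=0}=0$, termwise integration gives the same conclusion for $f$. ∎

**Lemma 4.2.** For every $j$ we have $\mathbb S_j\rho=\Xi_j\rho$, where
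$$\Xi_j=\chi_p(S_j)\exp\sum_{m\ge1}\frac{z^m}{(m+1)!}\frac{\partial^m}{\partial a_j^m}\log\chi_p(S_j).$$

*Proof.* By (4.2) and flatness, there is a Novikov series $u$ over $\mathcal K$, without constant term, such that $\partial_iu=\chi_p(D_i)-D_i|_p$.

Expand the coefficients of $M$ at $z=0$, and work with Novikov series over $\mathcal K((z))$, adjoining the square roots $\alpha^{1/2}$. The series $M\rho e^{-u/z}$ is killed by all the operators $z\partial_i+(D_i\cup)-D_i|_p$. For $\beta\neq0$, one of these is invertible on the coefficient of $q^\beta$. Hence
$$M\rho e^{-u/z}=\rho|_{q=0}=\prod_\alpha\alpha^{1/2}b(z/\alpha)\cdot e_p|_{q=0}.$$

Stirling's series $G(\alpha)=\alpha^{1/2}e^{(\alpha\log\alpha-\alpha)/z}b(z/\alpha)$ satisfies the formal identity $G(\alpha)=\alpha\,G(\alpha-z)$. Put $U=\sum_\alpha(\alpha\log\alpha-\alpha)-u$. Then (S3) gives
$$\mathbb S_j\rho=q^{v^{(j)}}\exp\big((U-\tau_jU)/z\big)\rho.$$
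At $z=0$ this says $\chi_p(S_j)=q^{v^{(j)}}\exp(-\partial U/\partial a_j)$. Substituting into the Taylor expansion of $\tau_jU$ proves the lemma. ∎

**Proof of Theorem A for $w\ge v$.** Let $\mathbb E$ be an algebraically closed extension of $\mathbf k$ into which all the fields $\Lambda_\theta$ embed. Choose two stabilities, possibly equal, and arbitrary $\mathbf k$-embeddings of their Novikov fields into $\mathbb E$.

We obtain two cohomological field theories over $\mathbb E(\mathfrak t)$. By Proposition 3.2, $\Phi$ identifies their Frobenius algebras. We show that their matrices $R$ and $R'$ agree.

Let $\rho,\rho'$ be the two series attached to a standard $p$. They satisfy the same equations in Lemma 4.2. Suppose they first differ at order $z^k$, where $k\ge1$. Then $z^{-k}(\rho'-\rho)$ is also a solution. Its constant term is a joint eigenvector of the $S_j$ with eigenvalues $\chi_p(S_j)$, hence a multiple of $e_p$. So
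$$z^{-k}(\rho'-\rho)=c\rho+z\eta+O(z^2),\qquad c\ne0.$$
Apply $\mathbb S_j-\Xi_j$, take the coefficient of $z$, and apply $\chi_p$. The term in $\eta$ disappears, and we get $\partial c/\partial a_j=0$ for every $j$.

Now consider the factors $b(z/\alpha)$ in Lemma 4.1. Those with $\alpha|_{\mathfrak a}=0$ come from the tangent space of the standard component, so they are the same for both theories. For all the others, $1/\alpha\in\mathcal O$. Hence $c$ lies in $\mathbb E(\mathfrak a)[[t]]$ and is homogeneous of degree $-k$. Being independent of $a$, it is a power series in $t$ of negative degree. So $c=0$, a contradiction.

Thus $R-R'$ kills every standard idempotent. It is defined over $\mathbb E(\mathfrak t)$, so it also kills their conjugates. By Proposition 3.1 these are all the primitive idempotents; note that the factorization of $P$ takes place over $\overline{\mathbf k}$, so it does not depend on the embeddings. Therefore $R=R'$, and the two theories coincide.

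Taking $\theta=\theta'$ shows that the coefficients of $\Omega$ are fixed by $\operatorname{Aut}(\mathbb E/\mathbf k)$, so they lie in $\mathbf k$. This is part (1). Taking $\theta\ne\theta'$ gives part (2). ∎

## 5. Removing the framing

Let $X=\mathcal M_\theta(v,w)$ be arbitrary. Put $Y=\mathcal M_\theta(v,w+w')$, where $w'=(N,\dots,N)$ and $N$ is large and even. Let $\mathbb C^*$ scale the new framing, with parameter $a$. The fixed components are
$$\mathcal M_\theta(v-v',w)\times\mathcal M_\theta(v',w').$$
For large $N$, the component $X$, where $v'=0$, has strictly the smallest dimension. So $c=c_X=N|v|$ exceeds every other $c_F$. Write $\mathrm{Stab}=\mathrm{Stab}^+$.

**Proposition 5.1.** Let $\gamma_i\in H_T^*(F_i)$ be classes on fixed components. Coefficientwise in $q$,
$$\lim_{a\to\infty}a^{-c(2g-2+n)}\,\Omega^Y_{g,n}(\mathrm{Stab}\,\gamma_1,\dots,\mathrm{Stab}\,\gamma_n)$$
equals $\Omega^X_{g,n}(\gamma_1,\dots,\gamma_n)$ if all $F_i=X$, and is zero otherwise.

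*Proof.* Apply virtual localization [GP] for $\mathbb C^*$, keeping the $T$-equivariance and expanding in $1/a$.

A fixed stable map $f$ has a graph. Its vertices are the connected components of $f^{-1}(Y^{\mathbb C^*})$, and its edges are the remaining irreducible components. Repeatedly delete unmarked univalent vertices of genus zero, together with their edges. Call what remains the *core*, and call the deleted trees *tails*. Tails meet the core at nodes with nonzero smoothing weight, so this decomposition is locally constant on the fixed locus.

**Tails.** The sum over all tails attached at a point mapping to $F$ acts as the insertion
$$\sum_{\beta\ne0}q^\beta\sum_\Gamma\mathsf e(N_F)\,\mathrm{ev}_*\frac{[\Gamma]^{\rm vir}}{\mathsf e(N^{\rm vir}_\Gamma)(-\psi_\Gamma-\psi)}$$
at an extra marked point of the core. Here $\Gamma$ runs over the fixed components of $\overline M_{0,1}(Y,\beta)$ on which the marked point maps to $F$ and has nonzero cotangent weight.

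Since $\mathrm{ev}$ is proper, each $q$-coefficient lies in $H_T^*(F)[\psi]((1/a))$, with no localization in $T$. It has degree $1$, because $\overline M_{0,1}(Y,\beta)$ has virtual dimension $\dim Y-2$. Localizing the reduced class shows that it is divisible by $\hbar$. The insertion is therefore
$$\hbar\,C_F(q)\cdot1+O(1/a)\tag{5.1}$$
for a scalar series $C_F(q)$.

**Cores.** We compute the rank of the moving part of $\chi(f^*TY)$.

Consider an edge from $F$ to $F'$, with tangent weight $\omega$ at the first end. Split $f^*TY$ into line bundles, equivariantly for a finite cover of $\mathbb C^*$. A summand contributes to the invariant part of $\chi$ only if its end weights are $m\omega$ and $m'\omega$ with $m,m'\in\mathbb Z$. It then contributes $\mathbf 1_{m\ge0}-\mathbf 1_{m'>0}$.

The weights at each end are symmetric about zero, because $\mathbb C^*$ preserves the symplectic form. So the invariant part has rank $\frac12(\dim F+\dim F')$. The total rank is $\dim Y$, so the moving part has rank $c_F+c_{F'}$.

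Let a core vertex $y$ have genus $g_y$ and valence $d_y$ in the core, and let it carry $n_y$ of the original markings. Write $c_y=c_F$ for the component $F$ to which it maps. The normalization sequence gives
$$\operatorname{rk}\chi(f^*TY)^{\rm mov}=\sum_yc_y(2-2g_y-d_y)$$
for the core.

Both ends of each core edge are special points, so the core has no moving infinitesimal automorphisms. Its moving deformations are the smoothings of the nodes of nonzero weight. Let $\nu$ be the number of such nodes.

By (S1), a marking at $y$ contributes $O(a^{c_y})$. By (5.1), tails contribute $O(1)$. The total order in $a$ is therefore at most
$$\sum_yc_y\,(2g_y-2+d_y+n_y)-\nu.$$

The numbers in parentheses are nonnegative and sum to $2g-2+n>0$. A vertex where this number is positive is a curve, so $\nu\ge1$ whenever the core has an edge. The order $c(2g-2+n)$ can thus be reached only when the core is a single vertex mapping to $X$. By (S1), it also requires all $F_i=X$.

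In that case the fixed obstruction theory is that of $X$. The moving part contributes $a^{2c(g-1)}(1+O(1/a))$, with no sign because $N$ is even. In the limit, tails insert multiples of $1$. Terms containing a tail therefore vanish after pushing forward to $\overline M_{g,n}$. What remains is $\Omega^X_{g,n}$. ∎

**Proof of Theorem A.** The theorem holds for $Y$ by §4. It remains true on restriction to $T\times\mathbb C^*$, whose fixed locus is compact. Expansion in $1/a$ preserves rationality in $q$, since the coefficients lie in $\mathbf k\otimes\mathbb Q(\mathfrak t,a)$. By Lemma 2.1, $\Phi$ commutes with $\mathrm{Stab}$. Both assertions now pass to $X$ by Proposition 5.1. ∎

**Proof of Corollary D.** Take $\theta=\theta_+$. The modification of the product in [MO, §1.2] changes some signs of the $q_i$. It is the same for $X$ and $Y$, because $N$ is even.

The Baxter algebra is generated by the coefficients of the transfer matrices
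$$\mathsf T(u)=\operatorname{tr}_0\,(q^v\otimes1)\,\mathsf R_{0,w}(u),$$
where $\mathsf R$ is the Yangian $R$-matrix and $0$ denotes an auxiliary module. They commute with the divisor operators [MO, Theorem 1.3.1]. On $Y$, they therefore commute with all quantum multiplications, by Theorem C(1).

Let $a\to\infty$ in the stable basis, coefficientwise in $q$ and with $u$ fixed. The $R$-matrix for $w+w'$ is a product of $\mathsf R_{0,w}(u)$ and $\mathsf R_{0,w'}(u-a)$, and the second factor tends to $1$. So $\mathsf T^Y(u)$ tends to a block diagonal operator whose $X$-block is $\mathsf T^X(u)$.

For $\gamma\in H_T^*(X)$, Proposition 5.1 and (S1) show that $a^{-c}\,\mathrm{Stab}(\gamma)*$ tends to $(\gamma*)\oplus0$. Hence $\mathsf T^X(u)$ commutes with all quantum multiplications on $X$, and so is one itself.

At $q=0$, the transfer matrices are the vacuum matrix elements of $\mathsf R$. These generate cup product by all tautological classes [MO, Chs. 4–5], hence the whole classical ring [MN]. Nakayama's lemma completes the proof. ∎

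## 6. Positivity and semisimplicity

In this section $\mathbb C^*$ scales all the maps $B,I,J$ with weight one, and $t$ is its equivariant parameter. On $X$ this is the action of a subgroup of $T$. Put $\dim X=2d$ and
$$H=H^*_{\mathbb C^*}(X;\mathbb R)/(t-1).$$
This space is filtered by degree, with graded pieces $H^{2j}(X;\mathbb R)$.

**Lemma 6.1.** The filtration has a unique orthogonal splitting $H=\bigoplus H_j$, and $(-1)^j(\,,\,)$ is positive definite on $H_j$.

*Proof.* The action contracts $X_0$ to a point $0$. The fibre $L=\pi^{-1}(0)$ has dimension at most $d$ and is homotopy equivalent to $X$. Let $\mathbb C^*$ act on $\mathbb C$ with weight one, and put
$$\overline X=\big((X\times\mathbb C)\setminus(L\times0)\big)/\mathbb C^*.$$
This is a projective orbifold of dimension $2d$. It has a semismall map $\bar\pi$ to the corresponding projective closure of $X_0$. The class $t$ descends to the pullback $\eta$ of an ample class.

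The removed locus has codimension at least $d+1$. Hence
$$H^{2j}_{\mathbb C^*}(X)\cong H^{2j}(\overline X)\qquad(j\le d).$$
These groups are spanned by tautological classes, so they have type $(j,j)$.

For a class in $H^{4d}_{\mathbb C^*}(X)$, the integrals over $X$ and $\overline X$ agree. This follows by localization on $\overline X$ for the action scaling $\mathbb C$: the divisor at infinity contributes zero for degree reasons. Thus $H$ is identified with $H^{2d}(\overline X;\mathbb R)$ and its intersection form, filtered by the subspaces $\eta^{d-j}H^{2j}(\overline X)$.

The complex $R\bar\pi_*\mathbb Q[2d]$ is perverse and pure, so $\eta$ satisfies hard Lefschetz [BBD, §6.2]. Let $\omega$ be ample. The forms $\int(\eta+\varepsilon\omega)^{2d-2j}xy$ on $H^{2j}(\overline X)$ are nondegenerate for all $\varepsilon\ge0$, so their signatures are constant. As in [dCM], the Hodge–Riemann relations therefore hold for $\eta$. Its Lefschetz decomposition is the required splitting. ∎

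**Proof of Theorem B.** Transposition
$$(B_h,B_{\bar h},I,J)\mapsto(B_{\bar h}^{\mathsf t},B_h^{\mathsf t},J^{\mathsf t},I^{\mathsf t})$$
is a $\mathbb C^*$-equivariant isomorphism $\iota:X_\theta\to X_{-\theta}$ that dualizes the tautological bundles. Put $\epsilon=\iota^*\Phi_{-\theta,\theta}$. By Theorem A,
$$\epsilon(x*_qy)=\epsilon(x)*_{q^{-1}}\epsilon(y).$$

By Lemma 2.1, $\epsilon$ is a filtered isometry of $H$. It acts on $H^{2j}(X)$ by $(-1)^j$, because that group is spanned by tautological classes. By uniqueness in Lemma 6.1, it acts on $H_j$ by $(-1)^j$.

Choose $q$ with all $|q_i|=1$, outside the poles of the structure constants. These constants have rational coefficients, and $\bar q=q^{-1}$. So $x^\star=\epsilon(\bar x)$ is an antilinear involution of the algebra $(H\otimes\mathbb C,*_q)$. By Lemma 6.1,
$$(x,x^\star)>0\qquad\text{for }x\ne0.$$

Suppose $x*x=0$, and put $y=x*x^\star$. Then $(y,y^\star)=(y*y,1)=0$, so $y=0$. Hence $(x,x^\star)=(y,1)=0$, and $x=0$.

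This specialization of the quantum ring is therefore reduced. So the discriminant of the trace form is nonzero, and the generic ring is semisimple. ∎

## 7. The Maulik–Oblomkov conjecture

The two varieties in Theorem C(2) are cyclic quiver varieties that differ only in their stability condition [Zh, §2.3]. Since $\Phi$ preserves divisors, Theorem A reduces us to $\mathrm{Hilb}^m(\mathcal A_n)$. We separate the eigenvalues there by the positions of their poles in the equivariant parameters.

### 7.1. Eigenvalues on the plane

Let $t_1,t_2$ be the tangent weights of $\mathbb C^2$, and put $\hbar=t_1+t_2$. For a partition $\lambda$, write $\lambda'$ for its transpose, $m_k(\lambda)$ for its number of parts equal to $k$, and $h_k(\lambda)$ for its number of hooks of length $k$.

Let $|\nu\rangle$ be the Nakajima basis of $H_T^*(\mathrm{Hilb}^m(\mathbb C^2))$, and let $D$ be the tautological divisor. Put $y=-q$. Up to a scalar depending only on $m$, $\hbar$ and $y$, which we drop, the formula of [OP] is
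$$D*=(D\cup)-\hbar\sum_{k\geq1}g_kN_k,\qquad g_k=\frac{ky^k}{1-y^k},\qquad N_k|\nu\rangle=k\,m_k(\nu)|\nu\rangle.$$

The classical idempotent of the fixed point $\lambda$ lifts to a quantum idempotent. Write its eigenvalue as
$$D|_\lambda-\hbar\,E_\lambda(x),\qquad x=t_1/\hbar,\qquad E_\lambda\in y\,\mathbb Q(x)[[y]].$$

**Lemma 7.1.** The coefficients of $E_\lambda$ are regular on $\mathbb P^1$ outside the open real interval $(0,1)$. With a suitable choice of which axis carries the rows,
$$E_\lambda(0)=\sum_k k\,m_k(\lambda)\,g_k,\qquad E_\lambda(1)=\sum_kk\,m_k(\lambda')\,g_k,\qquad E_\lambda(\infty)=\sum_kh_k(\lambda)\,g_k.$$

*Proof.* For $x\notin[0,1]$, no tangent weight at a fixed point vanishes. For $x=0$ or $1$, the weights of the tautological bundle still distinguish all partitions. In each case the classical ring is semisimple. By Hensel's lemma, the idempotents lift without poles there.

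At $t_1=0$, the formula of [OP] for $D\cup$ has only diagonal terms and terms that join two parts. So the quantum parts of the eigenvalues are $-\hbar\sum k\,m_k(\nu)g_k$, and these are distinct. The eigenvector for $\nu$ is a combination of basis vectors indexed by coarsenings of $\nu$. This defines a bijection $\lambda\mapsto\nu(\lambda)$.

The subtorus $t_1=0$ fixes one axis pointwise. Within its fixed locus, we can move the rows of $\lambda$ apart along that axis, obtaining a subscheme with multiplicities $\lambda$. The class $|\mu\rangle$ is supported on subschemes whose multiplicities coarsen $\mu$. So it restricts to zero at $\lambda$ unless $\lambda$ coarsens $\mu$.

The idempotent of $\lambda$ restricts to $1+O(y)$ at $\lambda$. Hence $\lambda$ coarsens $\nu(\lambda)$. A bijection of a finite poset with this property is the identity. This gives $E_\lambda(0)$, and symmetry gives $E_\lambda(1)$.

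Finally, $E_\lambda(\infty)$ is the first order correction in $\hbar$. It is therefore the diagonal entry of $\sum g_kN_k$ in the fixed point basis at $\hbar=0$. That basis is proportional to the Schur basis, and $N_k=p_kp_k^\perp$. By the Murnaghan–Nakayama rule, the diagonal entry of $N_k$ is the number of removable rim hooks of length $k$, which is $h_k(\lambda)$. ∎

**Lemma 7.2.** If $|\lambda|=|\mu|$ and $E_\lambda-E_\mu$ is independent of $x$, then $\lambda=\mu$.

*Proof.* The $g_k$ are linearly independent. Lemma 7.1 therefore gives, for all $k$,
$$h_k(\lambda)-h_k(\mu)=k\big(m_k(\lambda)-m_k(\mu)\big)=k\big(m_k(\lambda')-m_k(\mu')\big).$$
Suppose $\lambda\ne\mu$. Let $k$ be the largest index for which this number is nonzero; we may assume that the number is positive. Let $r$ and $s$ be the first row and the first column in which $\lambda$ and $\mu$ differ. Then
$$\lambda_r=k>\mu_r,\qquad\lambda'_s=k>\mu'_s.$$
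The box $(r,k)$ lies in $\lambda\setminus\mu$, so $s\le k\le\lambda_1$.

Put $C_\lambda=\sum_{(i,j)\in\lambda}z^{j-i}$, and let a bar denote $z\mapsto z^{-1}$. The character of the tangent space at $\lambda$, for $\hbar=0$, is
$$\sum_jh_j(\lambda)(z^j+z^{-j})=C_\lambda+\overline C_\lambda+(z-2+z^{-1})C_\lambda\overline C_\lambda.$$
Subtract the same identity for $\mu$, and put $f=C_\lambda-C_\mu$. The left side has top degree $k$. The right side is
$$f+\bar f+(z-2+z^{-1})C_\lambda\bar f+(z-2+z^{-1})f\,\overline C_\mu.$$

The top terms of $f$ and $\bar f$ are $z^{k-r}$ and $z^{k-s}$. So all four summands have positive leading coefficients, and the terms of highest degree cannot cancel. The third summand has degree $\lambda_1+k-s$. Hence $\lambda_1\le s$, and so $s=k=\lambda_1$.

Both partitions thus have at most $k$ columns. Their first $k-1$ columns agree, and $\lambda'_k>\mu'_k$. This contradicts $|\lambda|=|\mu|$. ∎

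### 7.2. Proof of Theorem C(2)

It suffices to prove simplicity after a specialization of the Novikov variables. We keep only the curves contracted by the Hilbert–Chow morphism.

The surface $\mathcal A_n$ has fixed points $p_0,\dots,p_n$. With $x=(n+1)t_1/\hbar$, the tangent weights at $p_i$ are $\hbar(x-i)$ and $\hbar(1-x+i)$. The localized cohomology is
$$\bigoplus_{m_0+\dots+m_n=m}\ \bigotimes_iH_T^*\big(\mathrm{Hilb}^{m_i}(T_{p_i}\mathcal A_n)\big)_{\rm loc}.$$

By [MOb1, Theorem 2.1 and Corollary 2.2], the specialized operator $D*$ is the sum of the operators of §7.1 on the factors. A divisor induced from a class $\omega\in H^2_T(\mathcal A_n)$ acts by the scalar $\sum m_i\,\omega|_{p_i}$. These scalars determine $(m_0,\dots,m_n)$.

Suppose two tuples of partitions $(\lambda^i)$ and $(\mu^i)$ have the same joint eigenvalue. Then $|\lambda^i|=|\mu^i|$ for all $i$, and
$$\sum_{i=0}^n\big(E_{\lambda^i}-E_{\mu^i}\big)(x-i)=0.$$
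By Lemma 7.1, the coefficients of the $i$-th summand have poles only in $(i,i+1)$. These intervals are disjoint. So no coefficient of any summand has a pole on $\mathbb P^1$, and each summand is independent of $x$. Lemma 7.2 gives $\lambda^i=\mu^i$ for all $i$. ∎

## 8. Divisors do not always generate

We construct an automorphism that fixes all divisors but acts nontrivially on cohomology. Automorphisms of this kind appear in [Li]. The example was suggested by the involution of the affine Grassmannian studied in [AH].

**Proof of Theorem C(3).** Take $Q$ of type $E_7$, in Bourbaki's numbering, with
$$w=\epsilon_4,\qquad v=(4,6,8,12,9,6,3),\qquad\theta=\theta_+.$$
Then $\sum v_i\alpha_i$ is the fundamental weight $\varpi_4$, and $\dim X=12$. Since $Q$ is a tree and $|w|=1$, the torus $T$ acts on $X$ through the image of the $\mathbb C^*$ of §6.

**The automorphism.** The reflection functor at a vertex $i$ is a $\mathbb C^*$-equivariant isomorphism of quiver varieties [Maf]. It reflects the stability condition, and in K-theory it replaces $V_i$ by
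$$W_i+\sum_{j\sim i}V_j-V_i.$$
Here it preserves $v$, because $\varpi_4-\sum v_i\alpha_i=0$. For each $k\ge1$, it acts on the nonequivariant classes $\mathrm{ch}_k(V_j)$ through the reflection representation.

The longest element of the Weyl group of $E_7$ is $-1$. A composite of reflection functors therefore gives an isomorphism $X_\theta\to X_{-\theta}$ that negates every $\mathrm{ch}_k(V_i)$ with $k\geq1$. Composing with transposition gives an equivariant automorphism $\sigma$ of $X$ such that, in $H^*(X)$,
$$\sigma^*\mathrm{ch}_k(V_i)=(-1)^{k+1}\mathrm{ch}_k(V_i)\qquad(k\ge1).$$

In particular, $\sigma$ preserves $q^\beta$, so it is an automorphism of the quantum ring. It changes an equivariant divisor at most by a scalar. That scalar is zero, because $\sigma$ preserves integrals and $\int_X1\ne0$ by Lemma 6.1.

So $\sigma$ fixes the whole subalgebra generated by divisors. It remains to show that some $\mathrm{ch}_2(V_i)$ is nonzero.

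**Nonvanishing.** Twice the highest root has coordinates $(4,4,6,8,6,4,2)\le v$. It is dominant, so it is a weight of the representation with highest weight $\varpi_4$. So is its Weyl conjugate $2\alpha_i$, for any $i$. By [Na], the variety $\mathcal M_{\theta_+}(v-2\epsilon_i,w)$ is nonempty.

Choose a point of it. At the vertex $i$, the moment map equation gives a complex
$$V_i'\xrightarrow{\ \phi\ }U\xrightarrow{\ \psi\ }V_i',\qquad U=W_i\oplus\bigoplus_{j\sim i}V_j.$$
Stability makes $\psi$ surjective. Since $\dim U=2v_i$ and $\dim V_i'=v_i-2$, the space $\ker\psi/\operatorname{im}\phi$ has dimension at least $4$.

Let $K\subset\ker\psi$ be any subspace of codimension $2$ containing $\operatorname{im}\phi$. Replace $V_i'$ by $V_i=U/K$, with the projection $U\to V_i$ and the composite $V_i\to V_i'\to U$. The moment map equations still hold, and $W$ still generates.

This defines a map to $X$ from the Grassmannian of rank two quotients of $\ker\psi/\operatorname{im}\phi$. The bundle $V_i$ pulls back to an extension of a trivial bundle by the universal quotient bundle, whose $\mathrm{ch}_2$ is nonzero. Hence $\mathrm{ch}_2(V_i)\ne0$ and $\sigma^*\ne1$. ∎
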